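# The $C^{p'}$ conjecture for large $p$, and optimal regularity for gradient-diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension and for all large $p$, the gradient of a $p$-harmonic function is Hölder continuous with exponent at least $c(\log p)^{-17}$. This proves the $C^{p'}$-regularity conjecture in $\mathbb R^n$ for all $p\ge Cn(1+\log n)^{17}$. It also shows that, in a wide range of parameters, every solution of $u_t=|Du|^{q-2}\Delta_p^Nu$ has the spatial regularity of the Barenblatt solutions of Parviainen and Vázquez.

## 1. Introduction

Parviainen and Vázquez [PV] study the equation
$$u_t=|Du|^{q-2}\Delta_p^Nu,\qquad \Delta_p^Nu=\Delta u+(p-2)\frac{\langle D^2u\,Du,Du\rangle}{|Du|^2}.\tag{1}$$
They show that explicit radial solutions govern general solutions, both in the large-time behaviour and in Harnack's inequality. The corresponding statement about regularity is missing. For $q>2$, their Barenblatt solutions behave like $a(t)-b(t)|x|^{q/(q-1)}$ near the origin, so they are $C^{1,1/(q-1)}$ in space and no better. Is every solution this regular?

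For $q=p$, the elliptic form of this question is the **$C^{p'}$ conjecture**: if $p>2$ and $\Delta_pu=\operatorname{div}(|Du|^{p-2}Du)$ is bounded, then $u\in C^{1,1/(p-1)}_{\rm loc}$. The function $|x|^{p/(p-1)}$ shows that this exponent would be optimal.

### Previously known results

- Solutions are $C^{1,\beta}$ for some small unspecified $\beta$. This is due to Ural'tseva [U], DiBenedetto [D], Tolksdorf [T] and others in the elliptic case, and to Imbert, Jin and Silvestre [IJS] for (1).
- In the plane, Iwaniec and Manfredi [IM] found the optimal regularity of $p$-harmonic functions. Lindgren and Lindqvist [LL] obtained every exponent below the conjectured one, and Araújo, Teixeira and Urbano [ATU1] proved the conjecture. These works depend on planar quasiregular mappings.
- For $n\ge3$, [ATU2] treats special classes of solutions and reduces the conjecture to an estimate for $p$-harmonic functions with exponent above $1/(p-1)$. Perturbative results near $p=2$ are also available, for example [PRS].
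- Lee, Lian, Yun and Zhang [LLYZ] bounded $u_t$ for degenerate equations of $p$-Laplace type, and so linked the parabolic problem to the elliptic conjecture.

To my knowledge, the conjecture was open for large $p$ in every dimension $n\ge3$, and no lower bound of order $1/p$ was known for the $p$-harmonic exponent. This account of the literature is from memory.

### New results

**Theorem 1.** *There are absolute constants $c_*,C_*>0$ with the following property. Put*
$$\alpha_p=c_*(\log p)^{-17},\qquad p_0(n)=C_*\,n(1+\log n)^{17}.$$
*Let $n\ge2$ and $p\ge p_0(n)$. Then $\alpha_p>1/(p-1)$, and:*

*(a) every $p$-harmonic function on $\mathbb R^n$ with $u(x)=o(|x|^{1+\alpha_p})$ at infinity is affine;*

*(b) every $p$-harmonic function on an open subset of $\mathbb R^n$ is $C^{1,\alpha}_{\rm loc}$ for all $\alpha<\alpha_p$.*

**Theorem 2 (the $C^{p'}$ conjecture for large $p$).** *Let $p\ge p_0(n)$, and let $u$ be a bounded weak solution of $\Delta_pu=f\in L^\infty$ in $B_1\subset\mathbb R^n$. Then*
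$$\|u\|_{C^{1,1/(p-1)}(B_{1/2})}\le C(n,p)\big(\|u\|_\infty+\|f\|_\infty^{1/(p-1)}\big).$$

**Theorem 3 (Barenblatt regularity).** *Let $p\ge p_0(n)$ and $q>1+1/\alpha_p$. This includes the parabolic $p$-Laplace equation $q=p$. Every bounded viscosity solution of (1) satisfies, on compact subsets of its domain,*
$$|Du(x,t)-Du(y,s)|\le C\big(|x-y|^{1/(q-1)}+|t-s|^{1/q}\big).$$
*Here $C$ depends only on $n,p,q,\sup|u|$ and the sets. The spatial exponent is optimal.*

All three theorems follow from a flatness theorem whose threshold depends only logarithmically on $p$.

**Theorem 4.** *There is an absolute constant $\theta_0>0$ such that the following holds. Let $p\ge n+2$, let $u$ be $p$-harmonic in $B_4\subset\mathbb R^n$, and let $|e|=1$. If*
$$|u(x)-e\cdot x|\le(\theta_0/\log p)^8\quad\text{in }B_4,$$
*then $|Du(0)-e|\le1/4$.*

I do not settle the conjecture for $2<p<p_0(n)$. The constants and the power $17$ are not optimized.

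### The idea

Put $w=2u-e\cdot x$. An estimate of Evans and Smart [ES], proved in their study of infinity harmonic functions, says that flatness forces $|Dw|\le1$ up to a small error. The new observation is that the reverse inequality holds wherever a finite difference of $w$ is maximal. Thus
$$N(z)=\sup_x\,[w(x+z)-w(x)]$$
approximately solves the eikonal equation $|DN|=1$, and this makes it approximately convex. Since $N(0)=0$, we get $N(z)\le\frac12N(2z)$ up to a small error.

Consequently, halving the scale adds a small constant to the flatness instead of doubling it. After about $\log p$ halvings we are below the scale $p^{-1/2}$, where the Laplacian in the equation takes over.

The other ingredients adapt known ideas: doubling of variables from Ishii and Lions [IL], comparison with cones from Crandall, Evans and Gariepy [CE, CEG], the reduction to the homogeneous equation from [ATU1, ATU2], and a Bernstein bound for $u_t$ as in [LLYZ].

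## 2. Standard facts

We use linear elliptic theory [GT], linear parabolic Schauder theory, and the following results.

**(F1)** [D, T] If $|u|\le1$ and $|\Delta_pu|\le1$ weakly in $B_1$, then $\|Du\|_{C^\beta(B_{1/2})}\le C$, where $\beta\in(0,1)$ and $C$ depend only on $n,p$. On $\{Du\ne0\}$ the equation is locally uniformly elliptic. There $u\in W^{2,2}_{\rm loc}$, and $u$ is smooth if $\Delta_pu=0$.

**(F2)** The comparison principle holds for $p$-harmonic functions that are continuous on the closure of a bounded open set.

**(F3)** [JLM] Viscosity and weak solutions of $\Delta_pu=0$ coincide, and only test functions with nonzero gradient at the contact point are needed. In particular, a $C^1$ function that solves $\Delta_p^Nu=0$ classically on $\{Du\neq0\}$ is $p$-harmonic.

**(F4)** [IJS, Theorem 1.1, Sections 2 and 5] A bounded viscosity solution of (1) in $B_1\times(-1,0]$ has a Hölder continuous spatial gradient in $B_{1/2}\times(-1/4,0]$. The exponent and norm depend only on $n,p,q,\sup|u|$. On interior cylinders, $u$ is a uniform limit of smooth solutions of
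$$u_t=s^{q-2}\Big(I+(p-2)\frac{Du\otimes Du}{s^2}\Big):D^2u,\qquad s=\sqrt{|Du|^2+\varepsilon^2}.\tag{2}$$
Their spatial gradients are locally bounded in terms of the same data, uniformly in $\varepsilon\in(0,1)$.

We write $X:Y=\operatorname{tr}(XY)$ and $X[\xi]=\langle X\xi,\xi\rangle$ for symmetric matrices.

## 3. Proof of Theorem 4

In this section $C$ denotes an absolute constant, and $\theta_0\le10^{-4}$ is a sufficiently small absolute constant. Put
$$\theta=\frac{\theta_0}{\log p}\le\theta_0,\qquad\lambda=\theta^8,\qquad\kappa=\frac1{p-2},\qquad A(P)=P\otimes P+\kappa|P|^2I.$$
Since $n\kappa\le1$, we have
$$\operatorname{tr}A(P)\le2|P|^2.$$
On $\{Du\ne0\}$, the equation reads
$$A(Du):D^2u=0.\tag{3}$$
Define
$$v=u-e\cdot x,\qquad w=2u-e\cdot x,\qquad W=Du\cdot Dv=|Du|^2-e\cdot Du.$$
Then
$$|v|\le\lambda,\qquad|Dw|^2=1+4W,\qquad|Du|^2\le1+2W.\tag{4}$$

### 3.1. The Evans–Smart estimate, uniformly in $p$

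**Lemma 5.** *In $B_3$ we have $|Dw|\le1+\theta^2$ and $|Dv|\le2$.*

*Proof.* Choose a smooth radial cutoff $0\le\zeta\le1$, equal to $1$ on $B_3$ and supported in $B_{7/2}$, with $|D\zeta|+\|D^2\zeta\|_{\rm op}\le C$. We claim that
$$\Phi=\zeta^2W+v^2/\lambda\le C\sqrt\lambda\quad\text{on }\overline B_{7/2}.$$
We may assume $\max\Phi>\lambda$. At a maximum point we then have $\zeta>0$ and $W>0$. So the point is interior, $P=Du\neq0$, and $u$ is smooth nearby.

Let $H=D^2u$, $A=A(P)$ and $h=(\operatorname{tr}HAH)^{1/2}\ge|HP|$. Differentiating (3) gives $\mathcal Lu_{x_k}=0$, where
$$\mathcal L=A:D^2+b\cdot D,\qquad b=2HP+2\kappa(\Delta u)P.$$
By (3), $b\cdot P=0$. Hence $b$ is the orthogonal projection of $2HP$ onto $P^\perp$. In particular $|b|\le2h$ and $|b\cdot Dv|=|b\cdot e|\le2h$. It follows that
$$\mathcal LW=2h^2,\qquad\mathcal L(v^2)=2A[Dv]+2v\,b\cdot Dv\ge2W^2-4\lambda h.$$

Since $DW=H(2P-e)$, we have $A[DW]\le h^2(1+4W)$. The Cauchy–Schwarz inequality and (4) give
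$$\begin{aligned}\mathcal L(\zeta^2W)&=2\zeta^2h^2+W\mathcal L(\zeta^2)+4\zeta\langle AD\zeta,DW\rangle\\&\ge2\zeta^2h^2-C\zeta h(1+W)-C(1+W)^2\\&\ge\zeta^2h^2-C(1+W)^2.\end{aligned}$$
Also $\zeta^2h^2-4h\ge-4\zeta^{-2}$. At the maximum point, therefore,
$$0\ge\mathcal L\Phi\ge2W^2/\lambda-4\zeta^{-2}-C(1+W)^2.$$
For small $\theta_0$ this yields $\zeta W\le C\sqrt\lambda$, which proves the claim.

Thus $W\le C\theta^4$ in $B_3$. The lemma follows from (4) and $Dv=(Dw-e)/2$. ∎

### 3.2. A two-point inequality

**Lemma 6.** *Let $\psi,\chi$ be $C^1$, and suppose that*
$$u(x+z)-u(x)-\psi(z)+\chi(x)$$
*has a local maximum at $(x,z)$. Put $P=Du(x)$ and $Q=Du(x+z)$. Then*
$$Q=D\psi(z),\qquad P=Q+D\chi(x).\tag{5}$$
*Suppose also that $P,Q\ne0$, that $\psi,\chi$ are $C^2$ near $z,x$ respectively, and that $D^2\psi(z)\le\Lambda I$ with $\Lambda\ge0$. Then, for $\omega=0$ and for every unit vector $\omega$,*
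$$A(P):D^2\chi(x)\le4\Lambda|D\chi(x)|^2+4\kappa|P|^2D^2\psi(z)[\omega].\tag{6}$$

*Proof.* The identities (5) are the first-order conditions. Regard $x$ and $y=x+z$ as independent variables. The second-order condition says that, for all vectors $\xi,\xi'$,
$$D^2u(y)[\xi']-D^2u(x)[\xi]+D^2\chi[\xi]\le D^2\psi[\xi'-\xi].$$
Take $(\xi,\xi')=(P/|P|,Q/|Q|)$ with weight $1$. Add the inequalities for the pairs $(e_i,e_i)$ with weight $\kappa$, where $(e_i)$ is an orthonormal basis. If $|\omega|=1$, choose $e_1=\omega$ and replace the pair $(e_1,e_1)$ by $(e_1,-e_1)$.

The terms containing $D^2u$ vanish by (3). Multiply by $|P|^2$ and use
$$\Big|\frac P{|P|}-\frac Q{|Q|}\Big|\le\frac{2|P-Q|}{|P|}=\frac{2|D\chi|}{|P|}.$$
This gives (6). ∎

### 3.3. Halving the scale

Define
$$m(\rho,r)=\max\Big\{\frac{v(x+z)-v(x)}r:\ |x|\le\rho,\ |z|=r\Big\}.$$
The next lemma is the main new step.

**Lemma 7.** *If $0<r\le\theta^5$ and $0<\rho\le2-\theta$, then*
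$$m(\rho,r)\le m(\rho+\theta,2r)+3\theta.$$

*Proof.* Let $(x_0,z_0)$ attain $m(\rho,r)$, and put $R=r/\theta\le\theta^4$. Define
$$\varphi(z)=(1-\theta^2)\sqrt{|z-z_0|^2+\theta^4R^2},\qquad\chi(x)=R\theta^{-9}v(x)^2-3R\theta^{-2}|x-x_0|^2.$$
We maximize
$$\Phi(x,z)=w(x+z)-w(x)-\varphi(z)+2\chi(x)$$
over $|x-x_0|\le\theta$, $|z-z_0|\le R$. The points $x$, $x+z$ and $x+2z_0$ all lie in $B_3$. On this set,
$$|D\varphi|\le1-\theta^2,\qquad D^2\varphi\le\frac I{\theta^2R},\qquad\chi\le R\theta^7,\qquad|D\chi|\le\frac{10R}\theta\le\frac{\theta^2}4.\tag{7}$$
For the bounds on $\chi$ we used $|v|\le\theta^8$ and $|Dv|\le2$.

*Step 1: the maximum is not attained on $|x-x_0|=\theta$.* By Lemma 5,
$$\Phi(x_0,z_0)\ge w(x_0+z_0)-w(x_0)-\theta^2R\ge-R.\tag{8}$$
If $|x-x_0|=\theta$, then $\Phi(x,z)\le2(R+r)+2R\theta^7-6R<-R$.

*Step 2: the maximum is not interior.* Suppose that it is. The function $\Phi/2$ has the form in Lemma 6, with $\psi(z)=(\varphi(z)+e\cdot z)/2$. By (5) and (7),
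$$|2Q-e|\le1-\theta^2,\qquad|2P-e|\le1-\theta^2/2.$$
Hence $P,Q\ne0$, so $\chi$ is smooth near $x$. Moreover $|P|\le1$, and (4) gives $W(x)\le-\theta^2/8$.

We have $A(P):D^2v(x)=0$ and $A(P)[Dv(x)]\ge W(x)^2$. Therefore
$$A(P):D^2\chi\ge2R\theta^{-9}W^2-12R\theta^{-2}\ge\tfrac1{32}R\theta^{-5}-12R\theta^{-2}.$$
On the other hand, (6) with $\omega=0$ and $\Lambda=1/(2\theta^2R)$ gives
$$A(P):D^2\chi\le200R\theta^{-4}.$$
These bounds are incompatible for $\theta\le10^{-4}$.

*Step 3: approximate convexity.* By Steps 1 and 2, a maximum point $(x,z)$ satisfies $|z-z_0|=R$. From (7) and (8),
$$w(x+z)-w(x)\ge w(x_0+z_0)-w(x_0)+(1-3\theta^2)R.\tag{9}$$
The parallelogram identity gives
$$\tfrac12\big(|z|+|z-2z_0|\big)\le\sqrt{R^2+r^2}=R\sqrt{1+\theta^2}.$$
Use Lemma 5 to compare $w(x+z)$ with $w(x)$ and with $w(x+2z_0)$, and average the two bounds:
$$w(x+z)\le\tfrac12\big(w(x)+w(x+2z_0)\big)+(1+2\theta^2)R.$$
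Together with (9), this gives
$$w(x_0+z_0)-w(x_0)\le\tfrac12\big(w(x+2z_0)-w(x)\big)+5\theta r.$$
Substitute $w=2v+e\cdot x$. The linear terms cancel. Since $|x|\le\rho+\theta$, we obtain
$$2r\,m(\rho,r)\le2r\,m(\rho+\theta,2r)+5\theta r.\qquad∎$$

### 3.4. Completion of the proof

Let $k=\lceil\log p\rceil$ and $r=2^{-k}\theta^5$. Then $k\theta\le2\theta_0$ and $r^2\le\theta^{10}/p$. Applying Lemma 7 $k$ times gives
$$m(1,r)\le m(1+k\theta,\theta^5)+3k\theta\le2\theta^3+6\theta_0\le\tfrac18.\tag{10}$$

Put $\eta(s)=s/4-s^2/(8r)$ for $0\le s\le r$. We claim that
$$\Psi(x,z)=v(x+z)-v(x)-\eta(|z|)-2r|x|^2\le0\qquad\text{for }|x|\le1,\ |z|\le r.$$
This is clear for $z=0$. It holds for $|z|=r$ by (10), and for $|x|=1$ because $|Dv|\le2$. A positive maximum would therefore be interior, with $z\ne0$. It would also satisfy $r|x|^2\le|z|$, again because $|Dv|\le2$.

Apply Lemma 6 at such a point, with $\psi(z)=e\cdot z+\eta(|z|)$ and $\chi(x)=-2r|x|^2$. We have $|Q-e|\le1/4$ and $|P-Q|\le4r$, so $|P|,|Q|\ge1/2$. With $\omega=z/|z|$,
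$$D^2\psi\le\frac I{4|z|},\qquad D^2\psi[\omega]=-\frac1{4r},\qquad|D\chi|^2\le16r|z|.$$
Thus (6) gives
$$-8r|P|^2\le16r-\kappa|P|^2/r,$$
and so $\kappa\le72r^2\le72\,\theta^{10}/p$. This contradicts $\kappa>1/p$, and the claim follows.

Taking $x=0$, we find $v(z)-v(0)\le|z|/4$ for $|z|\le r$. Hence $|Dv(0)|\le1/4$, and Theorem 4 is proved. ∎

## 4. The Liouville theorem

The small absolute constant $c_*$ is fixed in Lemma 8. We then take $C_*$ so large that $p\ge p_0(n)$ implies
$$p\ge n+2,\qquad n/p\le\alpha_p.\tag{11}$$
This is possible because $p/(\log p)^{17}$ is increasing for large $p$, and $\log p_0(n)\le(18+\log C_*)(1+\log n)$. Note that (11) gives $\alpha_p\ge2/p>1/(p-1)$.

In this section write $\alpha=\alpha_p$ and $M(S)=\max_{\overline B_S}|u|$. Constants $C$ are still absolute.

**Lemma 8.** *Assume (11). Let $u$ be $p$-harmonic on $\mathbb R^n$, with $u(0)=0$, $M(1)=1$, and $M(S)\le S^{1+\alpha}$ for all $S\ge1$. Then $|Du-e|\le1/4$ in $B_1$ for some unit vector $e$.*

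*Proof.* Put
$$\tau=\frac{p-n}{p-1},\qquad T=\frac1\alpha,\qquad\sigma=\alpha\log\frac1\alpha.$$
Then $0<1-\tau\le\alpha\le\sigma$ and $T^\alpha=\exp\sigma$. Also $\sigma$ is small when $c_*$ is small.

The function $|\cdot-x|^\tau$ is $p$-harmonic away from $x$. Comparison in $B_S(x)\setminus\{x\}$ gives
$$u(y)-u(x)\le\Big(\max_{\overline B_S(x)}u-u(x)\Big)\Big(\frac{|y-x|}S\Big)^\tau\qquad\text{for }|y-x|\le S.\tag{12}$$
The same holds for $-u$.

After a change of sign, we may assume $u(y_0)=1$ for some $|y_0|\le1$. Apply (12) to $u$ with $(x,y,S)=(0,y_0,T)$, and to $-u$ with $(x,y,S)=(y_0,0,T-1)$. This gives
$$\max_{\overline B_T}u\ge T^\tau,\qquad\min_{\overline B_T}u\le1-(T-1)^\tau.\tag{13}$$
For $x,y\in\overline B_T$, inequality (12) with $S=T^2$ gives
$$|u(y)-u(x)|\le\frac{(T^2+T)^{1+\alpha}+T^{1+\alpha}}{T^{2\tau}}\,|y-x|^\tau\le(1+C\sigma)|y-x|^\tau.$$

Let $U(x)=u(Tx)/T$. Since $s^\tau\le s+1-\tau$ for $s\ge0$, we obtain
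$$|U(y)-U(x)|\le|y-x|+C\sigma\qquad\text{on }\overline B_1.\tag{14}$$
By (13) and the maximum principle, there are unit vectors $e,e'$ with $U(e)\ge1-C\sigma$ and $U(e')\le-1+C\sigma$. Then (14) gives $|e-e'|\ge2-C\sigma$, and hence $|e+e'|\le C\sqrt\sigma$.

For any unit vector $a$ we have $|x-a|\le1-a\cdot x+|x|^2/2$. Using (14) with $y=e$ and with $y=e'$, we get
$$e\cdot x-\tfrac12|x|^2-C\sigma\le U(x)\le-e'\cdot x+\tfrac12|x|^2+C\sigma\qquad\text{on }\overline B_1.$$
Therefore $|U(x)-e\cdot x|\le C\sigma$ for $|x|\le5\sqrt\sigma$.

For $|x_0|\le\sqrt\sigma$, consider the $p$-harmonic function
$$x\mapsto\frac{U(x_0+\sqrt\sigma\,x)-e\cdot x_0}{\sqrt\sigma}.$$
It differs from $e\cdot x$ by at most $C\sqrt\sigma$ in $B_4$. Since $\sigma\le17\alpha^{16/17}$,
$$C\sqrt\sigma\le Cc_*^{8/17}(\log p)^{-8}.$$
Fix $c_*$ so small that Theorem 4 applies. Then $|DU-e|\le1/4$ in $B_{\sqrt\sigma}$. Equivalently, $|Du-e|\le1/4$ in $B_{T\sqrt\sigma}$, which contains $B_1$. ∎

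**Proof of Theorem 1(a).** We may assume that $u(0)=0$ and that $u$ is not constant. Since $M(S)/S^{1+\alpha}\to0$, this ratio attains a positive maximum over $[j,\infty)$ at some $R_j$.

Lemma 8 applies to $u(R_jx)/M(R_j)$. It gives vectors $\xi_j\ne0$ with $|Du-\xi_j|\le|\xi_j|/4$ in $B_{R_j}$. Since $R_j\to\infty$,
$$0<\tfrac35|Du(0)|\le|Du|\le\tfrac53|Du(0)|\qquad\text{in }\mathbb R^n.$$
Each $u_{x_k}$ is therefore a bounded entire solution of the differentiated equation, which is uniformly elliptic and in divergence form. By Moser's Harnack inequality it is constant. ∎

## 5. From the Liouville theorem to sharp estimates

From now on constants may depend on $n$, $p$ and the other stated data.

**Proposition 9.** *Let $p\ge p_0(n)$, $0<\alpha<\alpha_p$ and $q=1+1/\alpha$. Let $K\ge1$ and $\beta\in(0,1)$. Suppose that $u\in C^1(B_1)$, that $|u|\le K$, and that the following two conditions hold.*

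*(H1) For every ball $B_r(x)\subset B_1$,*
$$r\sup_{B_{r/2}(x)}|Du|+r^{1+\beta}[Du]_{C^\beta(B_{r/2}(x))}\le K\Big(\operatorname*{osc}_{B_r(x)}u+r^{1+\alpha}\Big).$$

*(H2) On $\{Du\ne0\}$, we have $u\in W^{2,2}_{\rm loc}$ and $|Du|^{q-2}|\Delta_p^Nu|\le K$ almost everywhere.*

*Then $\|u\|_{C^{1,\alpha}(B_{1/2})}\le C(n,p,\alpha,\beta,K)$.*

*Proof. Step 1.* We show that
$$\operatorname*{osc}_{B_r(x_0)}u\le C\big(r^{1+\alpha}+r|Du(x_0)|\big)\qquad\text{for }x_0\in B_{1/2},\ 0<r\le\tfrac14.\tag{15}$$

Suppose not. Then for each $j\ge3$ there are a function $u_j$ satisfying the hypotheses, a point $x_j\in B_{1/2}$, and a number $g_j>|Du_j(x_j)|$ such that
$$S_j(r)=\frac{\operatorname{osc}_{B_r(x_j)}u_j}{r^{1+\alpha}+rg_j}$$
exceeds $j$ somewhere in $(0,1/4]$. Since $\limsup_{r\to0}S_j(r)\le2$, the function $S_j$ attains its maximum at some $r_j>0$. Since $S_j(r)\le2Kr^{-1-\alpha}$, we have $r_j\to0$.

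Put $\mu_j=\operatorname{osc}_{B_{r_j}(x_j)}u_j\ge j(r_j^{1+\alpha}+r_jg_j)$ and
$$U_j(x)=\frac{u_j(x_j+r_jx)-u_j(x_j)}{\mu_j}.$$
Then $U_j(0)=0$, $|DU_j(0)|\le1/j$ and $\operatorname{osc}_{B_1}U_j=1$. Because $r_j$ maximizes $S_j$,
$$\operatorname*{osc}_{B_R}U_j\le R^{1+\alpha}\qquad\text{for }1\le R\le1/(4r_j).$$
By (H1), a subsequence converges in $C^1_{\rm loc}(\mathbb R^n)$ to a function $U$.

Since $(1+\alpha)(q-1)=q$, condition (H2) gives
$$|DU_j|^{q-2}|\Delta_p^NU_j|\le Kr_j^q\mu_j^{1-q}\le Kj^{1-q}\qquad\text{a.e. on }\{DU_j\ne0\}.$$
On a ball compactly contained in $\{DU\ne0\}$, the $U_j$ thus solve linear uniformly elliptic equations with uniformly Hölder coefficients. The coefficients converge uniformly, and the right-hand sides tend to zero in $L^\infty$. Interior $W^{2,2}$ estimates allow us to pass to the limit. Linear regularity then shows that $\Delta_p^NU=0$ classically there.

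By (F3), $U$ is $p$-harmonic on $\mathbb R^n$. By Theorem 1(a), it is affine. This contradicts $DU(0)=0$ and $\operatorname{osc}_{B_1}U=1$, so (15) holds.

*Step 2.* Fix $x_0\in B_{1/2}$ and put $g=|Du(x_0)|$. By (H1), $g\le g_0$ for a constant $g_0$ depending only on the data. By (H1) and (15),
$$\sup_{B_{r/2}(x_0)}|Du|+r^\beta[Du]_{C^\beta(B_{r/2}(x_0))}\le C(r^\alpha+g)\qquad\text{for }0<r\le\tfrac14.\tag{16}$$
Put $\rho=\frac14(g/g_0)^{1/\alpha}$.

Suppose first that $g>0$. By (16) with $r=\rho$, there is $\delta\in(0,1/4)$, depending only on the data, such that $|Du-Du(x_0)|\le g/2$ in $B_{2\delta\rho}(x_0)$. Define
$$\tilde u(x)=\frac{u(x_0+\delta\rho x)-u(x_0)}{g\delta\rho}.$$
In $B_2$ this function satisfies
$$\tfrac12\le|D\tilde u|\le\tfrac32,\qquad[D\tilde u]_{C^\beta}\le C,\qquad|\Delta_p^N\tilde u|\le C\rho\,g^{1-q}\le C.$$
Linear $W^{2,s}$ theory [GT, Chapter 9], with $s$ large, bounds $\tilde u$ in $C^{1,\alpha}(\overline B_1)$. Hence, for $|x-x_0|\le\delta\rho$,
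$$|Du(x)-Du(x_0)|\le Cg\rho^{-\alpha}|x-x_0|^\alpha\le C|x-x_0|^\alpha.$$

Now let $\delta\rho<|x-x_0|\le1/16$, where $g=0$ is allowed. Then $g\le C|x-x_0|^\alpha$, and (16) with $r=4|x-x_0|$ gives the same bound. For points of $B_{1/2}$ at larger distance, the bound follows from $|Du|\le g_0$. ∎

**Proof of Theorem 1(b).** After translating and scaling, we may assume $|u|\le1$ in $B_1$. Condition (H1) follows from (F1) by scaling, and (H2) is trivial. Apply Proposition 9. ∎

**Proof of Theorem 2.** By homogeneity we may assume $|u|\le1$ and $|f|\le1$. Take $\alpha=1/(p-1)<\alpha_p$, so that $q=p$. Condition (H2) follows from (F1) and the equation.

For $B_r(x)\subset B_1$, put $\mu=\operatorname{osc}_{B_r(x)}u+r^{1+\alpha}$. The function $(u(x+r\,\cdot)-u(x))/\mu$ is bounded by $1$ in $B_1$, and its $p$-Laplacian is bounded by $r^p\mu^{1-p}\le1$. Thus (F1) gives (H1), and Proposition 9 applies. ∎

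## 6. Proof of Theorem 3

Put $\alpha=1/(q-1)<\alpha_p$ and $\gamma=q-2>0$. By translation, scaling and covering, it suffices to consider a bounded solution in $B_4\times(-4,4)$ and to prove the estimate in $B_{1/4}\times(-1,1)$.

*Step 1: $u$ is Lipschitz in time on $B_2\times(-2,2)$.* We use Bernstein's method, as in [LLYZ]. By (F4), it suffices to bound $u_t$ for smooth solutions of (2) with $s\le C$ on $\overline B_3\times[-3,3]$, uniformly in $\varepsilon$.

Write (2) as $u_t=\mathcal A(Du):D^2u$, where $cs^\gamma I\le\mathcal A\le Cs^\gamma I$. The linearized operator
$$\mathcal P=\mathcal A:D^2+b\cdot D-\partial_t,\qquad b_l=\partial_{\xi_l}\mathcal A(Du):D^2u,$$
annihilates $u_t$ and every $u_{x_k}$.

Put $h=s^\gamma|D^2u|$ and $G=s^{1+\gamma}$. As a function of $Du$, $G$ has Hessian at least $\min(1,\gamma)s^{\gamma-1}I$. Consequently
$$\mathcal PG\ge ch^2/s,\qquad|u_t|+|DG|\le Ch,\qquad|b|\le Ch/s.$$

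Let $0\le\zeta\le1$ be a cutoff supported in $B_3\times(-3,3)$ and equal to $1$ on $B_2\times(-2,2)$. For $L\ge1$ and either sign, consider a maximum point of
$$\Phi=\pm\zeta^2u_t+LG$$
on $\overline B_3\times[-3,3]$. If $\zeta=0$ there, then $\Phi\le CL$.

Otherwise $D\Phi=0$ and $\mathcal P\Phi\le0$ at that point. The first condition gives $\zeta^2|Du_t|\le CLh$, with $C$ independent of $L$. Hence
$$|\mathcal P(\zeta^2u_t)|=\big|u_t\,\mathcal P(\zeta^2)+4\zeta\langle\mathcal AD\zeta,Du_t\rangle\big|\le Ch^2/s+CLh/\zeta.$$
The second condition now gives $(cL-C)h^2/s\le CLh/\zeta$. Fixing $L$ large, we obtain $\zeta h\le C$, and so again $\Phi\le C$. Thus $|u_t|\le C$ on $B_2\times(-2,2)$, and the Lipschitz bound passes to the limit $\varepsilon\to0$.

*Step 2: the spatial estimate.* Fix $t_0\in(-1,1)$. We check the hypotheses of Proposition 9 for $u(\cdot,t_0)$.

By (F4), $Du$ is Hölder continuous in $(x,t)$. Near a point where $Du\ne0$, the function $u$ is therefore a viscosity solution of a linear uniformly parabolic equation with Hölder coefficients. By Schauder theory it is a classical solution there. Step 1 gives
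$$|Du|^{q-2}|\Delta_p^Nu|=|u_t|\le C,$$
which is (H2).

For $B_r(x_0)\subset B_1$, put
$$\mu=\operatorname*{osc}_{B_r(x_0)}u(\cdot,t_0)+r^{1+\alpha},\qquad\ell=r^q\mu^{2-q}.$$
Then $\ell\le r^{1+\alpha}\le\min(1,\mu)$. The function
$$\tilde u(x,t)=\frac{u(x_0+rx,\,t_0+\ell t)-u(x_0,t_0)}\mu$$
solves (1) in $B_1\times(-1,0]$. By Step 1, $|\tilde u|\le1+C\ell/\mu\le C$. Applying (F4) to $\tilde u$ gives (H1).

Proposition 9 now bounds $u(\cdot,t_0)$ in $C^{1,\alpha}(B_{1/2})$, uniformly in $t_0$.

*Step 3: the estimate in time.* Let $x\in B_{1/4}$, $t,t'\in(-1,1)$ and $0<r\le1/4$. Comparing the gradients with spatial difference quotients of step $r$, and using Steps 1 and 2, we get
$$|Du(x,t)-Du(x,t')|\le Cr^\alpha+C|t-t'|/r.$$
For $t\ne t'$, take $r=\frac14(|t-t'|/2)^{1/(1+\alpha)}$. The right-hand side is then at most $C|t-t'|^{1/q}$, because $\alpha/(1+\alpha)=1/q$.

*Step 4: optimality.* The Barenblatt solutions of [PV, Sections 3 and 4] are viscosity solutions of (1). At each positive time they have the form
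$$\big(a-b|x|^{q/(q-1)}\big)_+^{(q-1)/(q-2)},\qquad a,b>0.$$
Near the origin, the length of their gradient is comparable to $|x|^{1/(q-1)}$. The spatial exponent therefore cannot be increased. ∎
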